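\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\guts}{\operatorname{guts}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\cut}{\backslash\backslash}
\newcommand{\cA}{\mathcal A}

\title{Guts, Murasugi sums and the volume of adequate links}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study hyperbolic links that have a geometrically $A$-adequate diagram with disk regions on an incompressible surface in a compact 3-manifold, or an $A$-adequate diagram in $S^3$. We prove that the volume of every such link is at least a universal constant times the absolute value of the second coefficient of its Jones-type polynomial.

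We also prove an estimate with explicit constants, which for alternating diagrams sharpens a theorem of Bavier and Kalfagianni. Along the way we show that the negative Euler characteristic of the guts of a spanning surface is superadditive under Murasugi sum.
\end{abstract}

\maketitle

\section{Introduction}

This paper shows that the Kauffman bracket bounds hyperbolic volume from below for semi-adequate link diagrams, whether or not they are alternating. We treat diagrams on incompressible surfaces in 3-manifolds together with classical diagrams in $S^3$. The results extend work of Bavier and Kalfagianni \cite{BK}, of Dasbach and Lin \cite{DL}, and of Futer, Kalfagianni and Purcell \cite{FKP}.

Let $M$ be a compact, orientable 3-manifold and $F$ a closed, connected, orientable surface in its interior. Set $N=M\setminus (F\times(-1,1))$. To a diagram $D\subset F$ of a link $L\subset F\times[-1,1]$, the paper \cite{BK} associates a polynomial
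\[J_0(D)=a_mt^m+a_{m-1}t^{m-1}+\dots+b_{n+1}t^{n+1}+b_nt^n .\]
It is the normalized Kauffman state sum over the states all of whose circles are contractible. The main theorem of \cite{BK} assumes that $M$ is irreducible, that $F$ and $\partial M$ are incompressible, and that $N$ is atoroidal and has no essential annulus with boundary in $\partial M$. It also assumes that $D$ is alternating, reduced, twist-reduced and checkerboard colorable, with disk regions. The resulting estimate is
\begin{equation}\label{eq:BK}
\vol(M\setminus L)\ \ge\ v_8\left(\max\{|a_{m-1}|,|b_{n+1}|\}-1-\tfrac12\chi(\partial M)\right),
\end{equation}
where $v_8=3.66386\ldots$ is the volume of the regular ideal octahedron. Here and below, \emph{hyperbolic} means of finite volume, with boundary components of genus at least two totally geodesic. Bavier \cite{Ba} later relaxed the hypothesis that $D$ be reduced. Related bounds in thickened surfaces are due to Champanerkar and Kofman \cite{CK} and Will \cite{Wi}. These results all concern alternating diagrams, and rest on work of Howie and Purcell \cite{HP}.

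Our main theorem applies to the geometrically $A$-adequate diagrams of \cite{BK}. In Section 2 we cut such a diagram into alternating pieces, and define $k(D)$ by counting the pieces whose reduced state graph is not a tree.

\begin{thm}\label{thm:main}
There is a universal constant $c>0$ with the following property. Let $F\subset M$ be incompressible and of positive genus. Let $L$ be a hyperbolic link with a geometrically $A$-adequate diagram $D\subset F$ whose regions are disks. Then
\begin{enumerate}
\item $\vol(M\setminus L)\ \ge\ v_8\big(|a_{m-1}|-k(D)-\chi(F)\big)+\vol(\guts(N))$,
\item $\vol(M\setminus L)\ \ge\ c\,|a_{m-1}|$.
\end{enumerate}
\end{thm}

The diagram need not be alternating, prime or twist-reduced. By symmetry, the analogous statement holds for $b_{n+1}$ when $D$ is geometrically $B$-adequate. The diagrams in \eqref{eq:BK} have $k(D)=1$, and for them we obtain a stronger inequality.

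\begin{cor}\label{cor:alt}
Let $L$ be a hyperbolic link satisfying the hypotheses of \eqref{eq:BK}, with $F$ of positive genus. Then
\[\vol(M\setminus L)\ \ge\ v_8\big(\max\{|a_{m-1}|,|b_{n+1}|\}-1-\chi(F)\big)+\vol(\guts(N)).\]
This bound is never smaller than \eqref{eq:BK}. If $\partial M$ is empty or a union of tori, it is larger by $v_8|\chi(F)|+\vol(\guts(N))$.
\end{cor}

For classical diagrams, where $J_0$ is the Jones polynomial, the same method gives the following.

\begin{thm}\label{thm:S3}
Every hyperbolic link $L\subset S^3$ with an $A$-adequate diagram $D$ satisfies
\[\vol(S^3\setminus L)\ \ge\ c\,|a_{m-1}|\qquad\text{and}\qquad \vol(S^3\setminus L)\ \ge\ v_8\big(|a_{m-1}|-k(D)\big).\]
\end{thm}

Thus the lower bound in the volumish theorem of Dasbach and Lin holds, with a smaller constant, for all hyperbolic semi-adequate links. The closest earlier result is the estimate $v_8(|a_{m-1}|-1-\|E_c\|)$ of \cite{FKP}, in which the correction $\|E_c\|$ counts certain product disks. To our knowledge, lower bounds in terms of coefficients alone were known only under further hypotheses on the diagram, such as heavy twisting or conditions on 2-edge loops; see \cite{FKP08, FKP, Gi, BMPW}. Our constant $c$ comes from the J{\o}rgensen--Thurston triangulation theorem. It is much smaller than $v_8$, and we do not compute it.

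The explicit estimates come from the following property of guts. Here $W$ is $S^3$ or a thickened surface, and spanning surfaces may be non-orientable.

\begin{thm}\label{thm:sum}
If $S\subset W$ is a Murasugi sum of essential spanning surfaces $S_1\subset W$ and $S_2\subset S^3$, then
\[-\chi(\guts(W\cut S))\ \ge\ -\chi(\guts(W\cut S_1))-\chi(\guts(S^3\cut S_2)).\]
\end{thm}

The proofs use an integer $\rho$, which measures the part of the cohomology of $W\cut S$ that is not dual to annuli and product disks. We show that $\rho$ is superadditive under Murasugi sum. The count behind this adapts Ozawa's proof \cite{Oz} that Murasugi sums preserve essential surfaces, which extends a theorem of Gabai \cite{Ga} and was refined by Kindred \cite{Ki}. The growth of $\rho$ in finite covers recovers the Euler characteristic of the guts, to which the theorem of Agol, Storm and Thurston \cite{AST} applies. But $\rho$ also detects solid torus pieces, which that theorem ignores. We bound their contribution by the volume using the finiteness argument of Kneser and Haken.

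Section 2 decomposes state surfaces into checkerboard surfaces. Section 3 introduces $\rho$, proves Theorem \ref{thm:sum}, and applies it to state surfaces. Section 4 contains the proofs of the volume estimates.

\section{Adequate diagrams and their alternating pieces}

In Sections 2 and 3, either $F$ has positive genus and $W=F\times[-1,1]$, or $F=S^2$ and $W=S^3$. Diagrams have at least one crossing and have disk regions. In particular they are connected.

\subsection{State graphs and state surfaces}
Resolving every crossing of $D$ in the $A$ direction produces the \emph{state circles}. We record each crossing by a segment with its ends on these circles. The \emph{state graph} $G_A$ has the circles as vertices and the segments as edges. Following \cite{BK}, $D$ is \emph{geometrically $A$-adequate} if the state circles are contractible in $F$ and $G_A$ has no loops. On $S^2$ this is ordinary $A$-adequacy. We assume it from now on.

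Two edges are \emph{parallel} if they form a 2-edge cycle that is contractible in the projection surface. For $G=G_A$, or for a connected loopless graph $G$ embedded in a surface, put
\[\beta(G)=e'(G)-v(G)+1\ \ge 0,\]
where $v$ counts vertices and $e'$ counts classes of parallel edges. The only property of $J_0$ that we need is
\begin{equation}\label{eq:coef}
|a_{m-1}|=\beta(G_A).
\end{equation}
See \cite[Section 2]{BK}, and \cite{DL06} for $F=S^2$.

The \emph{state surface} $S_A\subset W$ consists of disjoint disks below $F$ bounded by the state circles, joined by a half-twisted band at each crossing.

By a \emph{Tait graph} we mean a connected loopless graph $G$, with at least one edge, embedded with disk faces in $F$ or in $S^2$. In the latter case we call it \emph{planar}. It is the state graph of an alternating diagram $D(G)$, whose shaded and white regions correspond to the vertices and faces of $G$. The state surface $S(G)$ of $D(G)$ is the shaded checkerboard surface. We use the terms \emph{prime} and \emph{twist-reduced} as in \cite[Section 3]{BK}. They concern only curves that bound disks in the projection surface, and are called weakly prime and weakly twist-reduced in \cite{HP}.

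\subsection{Splittings}
A spanning surface $S\subset W$ is a \emph{Murasugi sum} of $S_1\subset W$ and $S_2\subset S^3$ if there is a ball $\mathbb B\subset \Int W$ such that
\begin{itemize}
\item $S_1=S\setminus\Int\mathbb B$ and $S_2=S\cap\mathbb B$;
\item $Q=S\cap\partial\mathbb B$ is a $2r$-gon, $r\ge1$, whose sides are properly embedded in $S$ and lie alternately on $\partial S_1$ and $\partial S_2$.
\end{itemize}

Let $U$ be a component of the complement of the state circles that contains a segment. Cap off its boundary circles and collapse the caps to vertices. The segments in $U$ then form a Tait graph $G_U$. If $F$ has positive genus, exactly one $G_U$ lies on $F$, and its faces are regions of $D$. The others are planar. The first assertion below is due to Ozawa \cite{Oz}.

\begin{lem}\label{lem:circles}
The surface $S_A$ is an iterated Murasugi sum of the surfaces $S(G_U)$, and $\beta(G_A)=\sum_U\beta(G_U)$.
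\end{lem}

\begin{proof}
Each state circle bounds a disk in $F$; on $S^2$ use the disk missing a fixed generic point. Choose a circle that is innermost among those whose disk contains segments. Its state disk and a cap above $F$ bound a ball. Inside this ball is a surface $S(G_U)$. Outside is the state surface obtained by erasing everything inside the circle. The first claim follows by induction.

Since every state circle separates $F$, the graphs $G_U$ are joined at vertices in the pattern of a tree. So $v-1$ is additive, and parallel edges lie in the same $G_U$.
\end{proof}

We decompose further by two moves on a Tait graph $G$.

\smallskip
\noindent\emph{Cut.} Let $\Delta$ be a disk in the surface such that $G\cap\partial\Delta$ is one vertex or one closed edge. Suppose that $G_1=G\setminus\Int\Delta$ and $G_2=G\cap\Delta$ both have more edges than $G\cap\partial\Delta$. Replace $G$ by the Tait graphs $G_1$ and $G_2$, regarding $G_2$ as planar.

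\smallskip
\noindent\emph{Flype.} Let $\Delta$ be a disk whose boundary crosses two edges $x,y$ once each and otherwise misses $G$. Flype the tangle in $\Delta$, so that the crossing $x$ moves next to $y$.

\begin{lem}\label{lem:moves}
For a cut, $S(G)$ is a Murasugi sum of $S(G_1)$ and $S(G_2)$, and $\beta(G)=\beta(G_1)+\beta(G_2)$. A flype produces a Tait graph with the same $\beta$ and an isotopic surface.
\end{lem}

\begin{proof}
A cut at a vertex is a boundary connected sum, which is a Murasugi sum with $r=1$. Additivity of $\beta$ is clear in this case.

Consider a cut along an edge $x$. Let $Q$ be the disk formed by the band of $x$ and its two vertex disks. After an isotopy of the diagram, $S(G_2)\setminus Q$ lies in a thin 1-handle $H$, whose core $\alpha$ joins the two vertex disks and runs parallel to $x$. The part of the white checkerboard surface of $D(G_1)$ between $\alpha$ and the crossing $x$ is a disk $\delta$. Its boundary consists of $\alpha$, two arcs of $\partial Q$, and the crossing arc at $x$. Take a collar of $Q$ on the side from which $\delta$ meets the crossing arc. The union of this collar, $H$, and a thickening of $\delta$ is a ball $\mathbb B$, since $\delta$ cancels $H$. This ball contains $S(G_2)$ and meets $S(G_1)$ in $Q\subset\partial\mathbb B$, which exhibits the Murasugi sum. (This plumbing underlies the geometric description of flypes in \cite{Ki2}.) The graphs $G_1$ and $G_2$ share two vertices and one parallel class of edges, so $\beta$ is additive.

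For a flype, the part of $S(G)$ over $\Delta$ is joined to the rest by the two bands $x$ and $y$. Rotating it by $\pi$ about an axis through these bands is an isotopy that transfers the half twist of $x$ to $y$. The numbers of vertices and edges do not change, and the cycles of the new graph correspond to those of $G$, with the same lengths and homotopy classes. Hence no loop appears and $\beta$ is unchanged.
\end{proof}

\begin{defn}
A \emph{splitting} of $D$ is a collection of Tait graphs, called \emph{pieces}, obtained from the $G_U$ by cuts and flypes, such that each piece is a single edge or has a prime, twist-reduced diagram. We let $k(D)$ be the least number of pieces with $\beta>0$ in a splitting of $D$.
\end{defn}

\begin{lem}
Splittings exist.
\end{lem}

\begin{proof}
If $D(G)$ is not prime, then $G$ has a cut at a vertex. Suppose it is prime but not twist-reduced. Then some contractible simple closed curve passes through two crossings $x,y$ in different twist regions, and otherwise runs in regions of one color.

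If the color is shaded, then $x\cup y$ bounds a disk containing further edges of $G$. Pushing its boundary slightly inward off the interior of $y$ gives a cut along $x$. If the color is white, then flypes move the whole twist region of $x$ into that of $y$, as in \cite{La}. Now induct on the number of edges, and then on the number of twist regions.
\end{proof}

If $F$ has positive genus, exactly one piece of a splitting lies on $F$. It carries $\pi_1(F)$, so it has $\beta\ge2$. In particular, if $D$ is prime, twist-reduced and alternating on such a surface, then $\{G_A\}$ is a splitting and $k(D)=1$.

\section{Guts of surfaces and Murasugi sums}

\subsection{Essential pairs and their guts}
A \emph{pair} $(Y,\lambda)$ is a compact oriented 3-manifold $Y$ without closed components, together with a closed 1-manifold $\lambda\subset\partial Y$. Write $R=\partial Y\setminus\lambda$. Loops in $\partial Y$ may be singular. They are taken transverse to $\lambda$, and intersections are counted in the domain.

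\begin{defn}\label{def:ess}
A pair is \emph{essential} if $Y$ is irreducible, and every loop in $\partial Y$ that is null-homotopic in $Y$ and meets $\lambda$ at most once lies in $R$ and is null-homotopic in $R$.
\end{defn}

A connected spanning surface $S\subset W$ is \emph{essential} if the pair $(W\cut S,\partial S)$ is, where $\cut$ denotes cutting. A disk in $S^3$ is essential. For other $S$ with $W\cut S$ irreducible, the loop theorem shows that this is the usual notion: the frontier $\widetilde S$ of a regular neighborhood of $S$ in the link exterior is incompressible and boundary incompressible.

Let $(Y,\lambda)$ be connected and essential. The \emph{parabolic locus} $P$ is a regular neighborhood of $\lambda$ in $\partial Y$. Let $2Y$ be the double of $Y$ along $\overline{\partial Y\setminus P}$. If $Y$ is a ball, its guts are empty. Otherwise $2Y$ is irreducible, and its boundary consists of incompressible tori. By \cite{JS, Jo} (see also \cite{AST}), finitely many disjoint $\pi_1$-injective annuli and tori, disjoint from $P$, cut $Y$ into three kinds of pieces:
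\begin{itemize}
\item $I$-bundles, with horizontal boundary in $R$ and vertical boundary consisting of cutting annuli and components of $P$;
\item Seifert fibered pieces;
\item $\guts(Y)$, whose double is the union of the hyperbolic pieces in the torus decomposition of $2Y$.
\end{itemize}
We put $\vol(\guts(Y))$ equal to half the volume of those hyperbolic pieces. We have $\chi(\guts(Y))\le0$, and the guts lift to the guts in finite covers. Gluing along incompressible tori does not change hyperbolic pieces, so it does not matter whether torus components of $R$ are regarded as cusps.

\subsection{A homological count}
Homology and cohomology have rational coefficients, and we identify $H_2(Y,\partial Y)$ with $H^1(Y)$. For a map $f\colon(T,\partial T)\to(Y,\partial Y)$ of a compact oriented surface, put
\[\ind(f)=\tfrac12|f^{-1}(\lambda)|-\chi(T).\]

\begin{defn}
The map $f$ is \emph{small} if $T$ is a disk whose boundary meets $\lambda$ at most twice, or an annulus whose boundary misses $\lambda$. Let $\cA(Y)\subset H^1(Y)$ be the span of the classes of small maps, and set
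\[\rho(Y)=\dim\big(H^1(Y)/\cA(Y)\big).\]
\end{defn}

A map of a connected surface with nonempty boundary is small exactly when its index is at most $0$.

By a \emph{tower} we mean the sequence of finite covers given by a descending chain of normal subgroups of $\pi_1$ with trivial intersection. Towers exist by residual finiteness \cite{He}. We use the following consequence of L\"uck's approximation theorem \cite{Lu} and the computation of $L^2$-Betti numbers by Lott and L\"uck \cite{LL}. If $Z$ is a compact, connected, orientable, irreducible 3-manifold with infinite fundamental group, and $Z^j\to Z$ is a tower with degrees $d_j$, then
\begin{equation}\label{eq:luck}
b_1(Z^j)/d_j\longrightarrow-\chi(Z).
\end{equation}

\begin{prop}\label{prop:limit}
Let $(Y,\lambda)$ be connected and essential, and let $Y^j\to Y$ be a tower with degrees $d_j$. Give $Y^j$ the preimage of $\lambda$. Then
\[\rho(Y^j)/d_j\longrightarrow-\chi(\guts(Y)).\]
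\end{prop}

\begin{proof}
We may assume that $Y$ is not a ball. Let $V=\guts(Y)$, let $\Phi$ be its frontier, and let $Z$ be the closure of the complement of the $I$-bundles. Then $\chi(Z)=\chi(V)$. We first show that
\begin{equation}\label{eq:squeeze}
b_1(V)-b_1(\Phi)\ \le\ \rho(Y)\ \le\ b_1(Z).
\end{equation}

A class in $H^1(Y)$ that vanishes on $Z$ comes from $H^1(Y,Z)$. By excision it comes from the base of the $I$-bundles, relative to the boundary circles that lie under $Z$. Such a class is dual to a combination of two-sided circles, and of arcs ending on the remaining boundary circles. Over these lie annuli that miss $\lambda$ and disks that meet $\lambda$ twice. So the class lies in $\cA(Y)$, which gives the upper bound.

Next let $f$ be small. Arrange that its boundary meets $P$ in one spanning arc for each point of $f^{-1}(\lambda)$. Its double is a proper map of a sphere, annulus or torus into $2Y$, whose class in $H^1(2Y)$ restricts to the class of $f$. If this map is inessential, its class is zero. Otherwise, by the enclosing theorem \cite{JS, Jo}, it is properly homotopic off the interiors of the hyperbolic pieces. In either case the class of $f$ vanishes on $V$. Hence $\rho(Y)$ is at least the rank of $H^1(Y)\to H^1(V)$. By Mayer--Vietoris, the image of this map contains every class that vanishes on $\Phi$. This gives the lower bound.

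The same argument applies to the lifted decomposition of $Y^j$. Each component of $V$ or $Z$ is irreducible and $\pi_1$-injective, with infinite fundamental group. Its preimages are disjoint unions of copies of the members of a tower. So by \eqref{eq:luck}, both $b_1(V^j)/d_j$ and $b_1(Z^j)/d_j$ tend to $-\chi(V)$. Each component of $\Phi$ is an annulus or torus with infinite image in $\pi_1(Y)$, so its preimage has $o(d_j)$ components. Thus $b_1(\Phi^j)/d_j\to0$, and the result follows from \eqref{eq:squeeze}.
\end{proof}

\subsection{Sums of pairs}
We need a form of Murasugi sum that passes to covers.

\begin{defn}
A pair $(Y,\lambda)$ is a \emph{sum} of $(Y_1,\lambda_1)$ and $(Y_2,\lambda_2)$ if the following hold.
\begin{itemize}
\item $Y=Y_1\cup Y_2$, and $E=Y_1\cap Y_2$ is a union of disjoint, properly embedded disks transverse to $\lambda$.
\item $\lambda$ cuts the boundary of each disk into a positive even number of arcs, called \emph{sides}, which are labelled alternately $1$ and $2$.
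\item $\lambda_i$ is the union of $\lambda\cap Y_i$ and the sides labelled $i$.
\end{itemize}
\end{defn}

If $S$ is a Murasugi sum of $S_1$ and $S_2$, then the pair of $S$ is a sum of the pairs of $S_1$ and $S_2$. Indeed, take $E=\partial\mathbb B\setminus\Int Q$, and give the label $i$ to the sides on $\partial S_i$. Pushing $E$ across $\mathbb B$ onto $Q$ identifies $(Y_1,\lambda_1)$ with $(W\cut S_1,\partial S_1)$. Pushing it across the complementary ball in $S^3$ does the same for $S_2$.

\begin{prop}\label{prop:sum}
A sum $(Y,\lambda)$ of essential pairs $(Y_1,\lambda_1)$ and $(Y_2,\lambda_2)$ is essential, and
\[\rho(Y)\ \ge\ \rho(Y_1)+\rho(Y_2).\]
\end{prop}

\begin{proof}
The manifold $Y$ is glued from irreducible manifolds along disks. So it is irreducible, and $\pi_2(Y)=0$. Let $f\colon T\to Y$ be small and in general position with respect to $E$. We simplify $f$ in three ways.
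\begin{enumerate}
\item[(i)] If $f^{-1}(E)$ contains a circle, cut $T$ along it and cap off with disks mapped to parallel copies of $E$. Discard any sphere.
\item[(ii)] If an arc of $f^{-1}(E)$ has both ends on one side, homotope it into that side. Then cut $T$ along it, and push the two copies off $E$.
\item[(iii)] Suppose an arc of $\partial T$ between consecutive points of $f^{-1}(E)$ maps into $R$, and is homotopic in $R$ rel endpoints into a side. Then push it across that side.
\end{enumerate}
Each step replaces $f$ by one or two small maps with the same total class. For each new map, the preimage of $E$ has fewer arcs, or equally many arcs and fewer circles. Hence $\cA(Y)$ is spanned by small maps to which no step applies. We call these \emph{reduced}.

\smallskip
\noindent\emph{Claim. If $f$ is reduced and meets $E$, then $\ind(f)=0$, and $E$ cuts $f$ into small maps to the pairs $(Y_i,\lambda_i)$.}
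\smallskip

Let $f^{-1}(E)$ consist of $\ell$ arcs. They cut $f$ into maps $f_s$, each to one of the $Y_i$, and we compute $\ind(f_s)$ using $\lambda_i$. An endpoint of an arc that lies on a side labelled $i$ is an intersection with $\lambda_i$ for the adjacent map to $Y_i$. It contributes nothing to the other adjacent map. Therefore
\begin{equation}\label{eq:index}
\sum_s\ind(f_s)=\tfrac12\big(|f^{-1}(\lambda)|+2\ell\big)-\big(\chi(T)+\ell\big)=\ind(f)\le0 .
\end{equation}

Suppose some $f_s$ has negative index. Then it is a disk meeting $\lambda_i$ at most once. Since $(Y_i,\lambda_i)$ is essential, its boundary is a null-homotopic loop in $R_i=\partial Y_i\setminus\lambda_i$. This loop runs through $E$, so it crosses the sides not labelled $i$. These are properly embedded lines in $R_i$.

Lift the loop to the universal cover of its component of $R_i$. There the lifted sides are dual to a tree, and the regions between them are simply connected. A closed path in a tree backtracks. So some subarc between consecutive intersections with the sides is homotopic, within its region, into a side. If this subarc lies in $E$, step (ii) applies. If not, step (iii) applies. Both contradict that $f$ is reduced.

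So every $f_s$ has nonnegative index. By \eqref{eq:index}, $f$ and all the $f_s$ have index zero. This proves the Claim.
\smallskip

The restriction to $Y_i$ of the class of $f$ is the sum of the classes of the $f_s$ that map to $Y_i$. By the Claim, restriction therefore sends $\cA(Y)$ into $\cA(Y_1)\oplus\cA(Y_2)$; for maps that miss $E$ this is immediate. Since $H^1(E)=0$, the map $H^1(Y)\to H^1(Y_1)\oplus H^1(Y_2)$ is onto. It induces a surjection of the quotients by $\cA$, which gives the inequality.

Finally, suppose that a loop violates Definition \ref{def:ess} for $(Y,\lambda)$. It bounds a small disk of negative index. Each of (i)--(iii) leaves at least one disk whose boundary violates the definition, so we may take the disk to be reduced. By the Claim it misses $E$, and so lies in some $Y_i$. Its boundary then lies in $R_i$ and is null-homotopic there. The components of $R\cap Y_i$ are obtained from $R_i$ by cutting along lines, so they are $\pi_1$-injective in $R_i$. Hence the boundary is null-homotopic in $R$, a contradiction.
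\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sum}]
Write $Y=W\cut S$ as the sum of $Y_1=W\cut S_1$ and $Y_2=S^3\cut S_2$. It is essential by Proposition \ref{prop:sum}. Choose a tower $Y^j\to Y$ with degrees $d_j$. Each $Y^j$ is a sum of the preimages $Y_1^j$ and $Y_2^j$, which are essential pairs. Hence $\rho(Y^j)\ge\rho(Y_1^j)+\rho(Y_2^j)$.

Since $\pi_1(Y_i)$ injects into $\pi_1(Y)$, the $Y_i^j$ are disjoint unions of copies of the members of a tower over $Y_i$. Also $\rho$ is additive under disjoint union. Divide by $d_j$ and apply Proposition \ref{prop:limit} to all three terms.
\end{proof}

\subsection{Guts and the second coefficient}
We now evaluate both quantities on the pieces of a splitting. Write $W_G$ for the manifold containing $S(G)$, and $Y_G=W_G\cut S(G)$.

\begin{lem}\label{lem:pieces}
Let $G$ be a Tait graph.
\begin{enumerate}
\item If $G$ is planar, then $S(G)$ is essential.
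\item If $D(G)$ is prime and twist-reduced, then $S(G)$ is essential and
\[-\chi(\guts(Y_G))\ \ge\ \beta(G)-1-\chi(W_G).\]
\item If $G$ is planar and $\beta(G)=1$, then $\rho(Y_G)\ge1$.
\end{enumerate}
\end{lem}

\begin{proof}
The manifold $Y_G$ consists of two balls, or two copies of $F\times I$, joined by 1-handles. So it is irreducible. Part (1) is then a case of Ozawa's theorem that $A$-adequate diagrams in $S^3$ have essential state surfaces; see \cite{Oz} or \cite[Theorem 3.19]{FKP}.

For (2), the planar case with $\beta(G)\le1$ is trivial. In all other cases, a class of $s$ parallel edges bounds at most $s-1$ bigon faces. Let $F_G$ be the surface containing $G$, and let $w$ be the number of faces that are not bigons. Euler's formula gives
\[w\ \ge\ \chi(F_G)-v(G)+e'(G)=\chi(F_G)+\beta(G)-1 .\]
If $G$ is planar, then $D(G)$ is not the standard diagram of a $(2,q)$-torus link, and Lackenby \cite[Theorem 5]{La} shows that $-\chi(\guts(Y_G))=w-2$. If $F_G$ has positive genus, then $D(G)$ is a twist-reduced, weakly generalized alternating diagram in $F\times[-1,1]$, with disk regions and infinite representativity. For such diagrams, Howie and Purcell \cite[Theorems 3.19 and 6.6]{HP} show that $S(G)$ is essential and that $-\chi(\guts(Y_G))=w-2\chi(F)$. In both cases (2) follows.

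For (3), perform cuts for as long as possible. A planar graph with a cut vertex admits a cut. So does one with two parallel edges and any further edge. Each final graph is therefore a single edge, a 2-cycle, or a 2-connected graph without parallel edges. By Lemma \ref{lem:moves}, one of them has $\beta=1$, and it must be a cycle of length $q\ge3$. By (1) and Proposition \ref{prop:sum}, it suffices to treat this cycle.

Its surface is an unknotted band with $q$ half twists. So $Y_G$ is a solid torus, and $\lambda$ can be oriented to have intersection number $q$ with the boundary of a meridian disk. If a small map represents $p$ times the class of that disk, its boundary meets $\lambda$ at least $|p|q$ times. Thus $p=0$, and $\rho(Y_G)=1$.
\end{proof}

\begin{thm}\label{thm:guts}
Let $D\subset F$ be geometrically $A$-adequate with disk regions, and let $Y=W\cut S_A$. Then $S_A$ is essential, and
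\begin{enumerate}
\item $-\chi(\guts(Y))\ \ge\ |a_{m-1}|-k(D)-\chi(W)$,
\item $\rho(Y)-2\chi(\guts(Y))\ \ge\ |a_{m-1}|$.
\end{enumerate}
\end{thm}

\begin{proof}
Choose a splitting that realizes $k=k(D)$, and let $\beta_1,\dots,\beta_k$ be the positive values of $\beta$ on its pieces. By Lemmas \ref{lem:circles} and \ref{lem:moves} and by \eqref{eq:coef}, $S_A$ is an iterated Murasugi sum of the surfaces of the pieces, and $\sum\beta_i=|a_{m-1}|$. These surfaces are essential by Lemma \ref{lem:pieces}. By Proposition \ref{prop:sum}, so are all the intermediate sums and $S_A$ itself.

Theorem \ref{thm:sum} and Lemma \ref{lem:pieces}(2) give
\[-\chi(\guts(Y))\ \ge\ \sum_{i=1}^k(\beta_i-1)-\chi(W),\]
which is (1). Pieces with $\beta_i=1$ are planar. By Proposition \ref{prop:sum} and Lemma \ref{lem:pieces}(3), there are at most $\rho(Y)$ of them. The other $\beta_i$ satisfy $\beta_i\le2(\beta_i-1)$. Since $\chi(W)\le0$, summing gives (2).
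\end{proof}

\section{Relations with hyperbolic volume}

We use two geometric results. Let $X$ be a compact orientable 3-manifold whose interior is hyperbolic of finite volume. Let $\Sigma\subset X$ be a two-sided essential surface, possibly disconnected. Each component $Y$ of $X\cut\Sigma$ is a pair, with $\lambda$ the cores of the annuli of $Y\cap\partial X$.

First, Agol, Storm and Thurston \cite[Theorem 9.1]{AST} and Miyamoto \cite{Mi} prove, respectively, that
\begin{equation}\label{eq:AST}
\vol(X)\ \ge\ \sum_Y\vol(\guts(Y)),\qquad \vol(\guts(Y))\ \ge\ -v_8\,\chi(\guts(Y)).
\end{equation}

Second, a theorem of J{\o}rgensen and Thurston, proved in detail in \cite{KR}, gives a universal constant $K$ with the following property. There is a union $\Gamma\subset X$ of disjoint simple closed geodesics, possibly empty, whose exterior $X_0$ has a triangulation with at most $K\vol(X)$ tetrahedra.

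\begin{prop}\label{prop:haken}
Every component $Y$ of $X\cut\Sigma$ satisfies $\rho(Y)\le20K\vol(X)$.
\end{prop}

\begin{proof}
Let $X_0$ be triangulated with $\tau\le K\vol(X)$ tetrahedra. No closed geodesic lies in a ball, so $X_0$ is irreducible. It is not a solid torus, so its boundary tori are incompressible.

Isotope $\Sigma$ to meet the solid tori around $\Gamma$ in as few meridian disks as possible, and put $\Sigma_0=\Sigma\cap X_0$. A compressing disk for $\Sigma_0$ would let us remove a meridian disk, because $\Sigma$ is incompressible and $X$ is irreducible. So $\Sigma_0$ is incompressible. Since $\Sigma$ has no spheres, disks or boundary parallel annuli, neither does $\Sigma_0$. As $\partial X_0$ consists of tori, $\Sigma_0$ is also boundary incompressible. We may therefore isotope it to be normal.

Cutting the triangulation along $\Sigma_0$ gives $Y$ a cell structure relative to $\partial Y$. Here a solid torus that meets $\Sigma$ is cut into 3-cells. One that misses $\Sigma$ contributes, up to homotopy, one 2-cell and one 3-cell. Each triangle is cut into \emph{rectangles} between parallel normal arcs, and at most four other regions. There are at most $4\tau$ triangles and at most $4\tau$ solid tori. So all but at most $20\tau$ of the 2-cells are rectangles.

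The relative cellular 2-cycles supported on rectangles thus form a subspace of codimension at most $20\tau$ in the space of all relative 2-cycles. It remains to show that their classes lie in $\cA(Y)$.

Take such a cycle with integer coefficients, and take oriented copies of the rectangles according to the coefficients. Each rectangle has two opposite sides on $\Sigma$. Each of its other two sides is an interior 1-cell or an arc in the parabolic locus $P$. The cycle condition lets us glue the interior sides in pairs, compatibly with orientations. The result is a proper map of a union of annuli and disks that represents the cycle. The annuli have boundary on $\Sigma$, so they miss $\lambda$. The boundary of each disk consists of two arcs on $\Sigma$ and two arcs in $P$. After a homotopy, each arc in $P$ meets $\lambda$ at most once. All these maps are small.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:S3}]
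Let $X$ be the exterior of $L$, and let $Y=W\cut S_A$. A hyperbolic link in $S^3$ is non-split, so its diagram has disk regions. Thus Theorem \ref{thm:guts} applies in both settings.

If $F$ has genus at least two, put $\Sigma=\widetilde S_A\cup(F\times\{\pm1\})$. Then $X\cut\Sigma$ consists of $Y$, the manifold $N$, and an $I$-bundle over $S_A$. Since $S_A$ is essential and $F$ is incompressible, none of these contains a compression or boundary compression of $\Sigma$.

If $F$ is a torus, then the tori $F\times\{\pm1\}$ are incompressible in $X$, and hence boundary parallel. They are not parallel to the boundary of a neighborhood of $L$, since they are incompressible in $M$. So $N$ is a pair of collars and has empty guts. In this case, and for $S^3$, put $\Sigma=\widetilde S_A$.

If $\partial X$ consists of tori, apply \eqref{eq:AST} and Proposition \ref{prop:haken} to $\Sigma\subset X$. Otherwise, double $X$ along its totally geodesic boundary, and apply them to the union of $\Sigma$, its mirror image and the doubling surface. This doubles the volume and produces two copies of $X\cut\Sigma$. In every case we obtain
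\begin{align*}
\vol(M\setminus L)&\ \ge\ -v_8\,\chi(\guts(Y))+\vol(\guts(N)),\\
\rho(Y)&\ \le\ 40K\vol(M\setminus L),
\end{align*}
where the term involving $N$ is absent for $S^3$.

The first inequality and Theorem \ref{thm:guts}(1) give the estimates involving $k(D)$, since $\chi(F\times I)=\chi(F)$ and $\chi(S^3)=0$. Both inequalities and Theorem \ref{thm:guts}(2) give
\[|a_{m-1}|\ \le\ \left(40K+\frac{2}{v_8}\right)\vol(M\setminus L).\]
So we may take $c=(40K+2/v_8)^{-1}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:alt}]
The diagram is prime and twist-reduced, and it is geometrically $A$- and $B$-adequate by \cite[Section 3]{BK}. So $k(D)=1$. The estimate follows from Theorem \ref{thm:main}(1), applied with both orientations of $M$.

To compare it with \eqref{eq:BK}, let $\mathcal I$ be the union of the $I$-bundle pieces of $N$ with negative Euler characteristic. No essential annulus in $N$ has its whole boundary in $\partial M$. So each component of $\mathcal I$ has a horizontal boundary component in $F\times\{\pm1\}$. These are disjoint $\pi_1$-injective subsurfaces that cover the bases, so $\chi(\mathcal I)\ge2\chi(F)$. Since $\chi(N)=\chi(F)+\frac12\chi(\partial M)$, we get
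\[-\chi(\guts(N))=-\chi(N)+\chi(\mathcal I)\ \ge\ \chi(F)-\tfrac12\chi(\partial M).\]
By Miyamoto's inequality in \eqref{eq:AST},
\[-v_8\,\chi(F)+\vol(\guts(N))\ \ge\ -\tfrac{v_8}{2}\chi(\partial M),\]
as required. The last assertion follows by setting $\chi(\partial M)=0$ in \eqref{eq:BK}.
\end{proof}

\begin{rem}
For a prime $A$-adequate diagram in $S^3$ with $a_{m-1}\ne0$, \cite[Theorem 5.14]{FKP} states that $-\chi(\guts(S^3\cut S_A))=|a_{m-1}|-1-\|E_c\|$. Theorem \ref{thm:guts}(1) therefore bounds the correction term: $\|E_c\|\le k(D)-1$.
\end{rem}

\begin{rem}
The alternating diagrams of \cite{Ba} may have non-contractible loops in $G_A$, and are then not geometrically adequate. They are prime and twist-reduced, so they need no splitting, and the results of \cite{HP} used in Lemma \ref{lem:pieces}(2) apply to them directly. The argument above then replaces the term $-\frac{v_8}{2}\chi(\partial M)$ by $-v_8\chi(F)+\vol(\guts(N))$ in the volume estimate for those diagrams too.
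\end{rem}

\begin{rem}
Let $G$ be a chain of $q$ triangles joined at vertices. Then $D(G)$ is a connected sum of $q$ trefoils. It has $|a_{m-1}|=q$, while its guts are empty and its simplicial volume is zero. So $k(D)$ cannot be replaced by a constant in Theorem \ref{thm:guts}(1). Also, the bound $c|a_{m-1}|$ does not extend to the simplicial volume of non-hyperbolic links. We do not know whether, for hyperbolic links, $k(D)$ can be replaced by $1$ in Theorems \ref{thm:main}(1) and \ref{thm:S3}.
\end{rem}

\end{document}
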